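# Host Universality: Sparse Bayesian Inference on Arbitrary Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the information in a sparse planted model depends on the network along which the model is observed. Hidden labels sit on the vertices of a host graph or hypergraph, and a bounded average number of noisy observations per vertex is made along its edges. We prove that the limiting mutual information is the same on all asymptotically regular hosts with vanishing codegree. The result holds for every finite label set, prior, arity and observation channel, with no assumption of convexity, expansion or uniqueness for belief propagation. In particular, every sparse stochastic block model has the same limiting mutual information on the hypercube, on high-dimensional tori and on the complete graph. The proof pairs a host with a perfectly symmetric cover and compares the two models where their conditional entropies are farthest apart.

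## 1. Introduction

Sparse planted models are a standard setting for the limits of statistical inference. They include the stochastic block model (SBM), group synchronization, planted constraint satisfaction and sparse-graph codes. Their basic invariant is the mutual information per vertex between the labels and the data, whose derivative measures how well a new observation can be predicted. Following the predictions of Decelle et al. (2011), Abbe and Montanari (2015) proved that its limit exists under a convexity assumption. Coja-Oghlan et al. (2018) computed the limit for a convex class that includes the disassortative SBM.

These results assume that every tuple of vertices is equally likely to be observed. Often only neighbors in a given network can be observed. We call that network the *host*. When it is regular and of large degree, the observed graph has the same local limit as in the usual model. Does it also have the same mutual information?

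Two methods answer this question in special cases. Interpolation treats spatially coupled hosts for convex models (Giurgiu, Macris and Urbanke, 2016). Local arguments treat models whose belief propagation recursion has a unique relevant fixed point, such as the symmetric two-community SBM (Abbe et al., 2021; Yu and Polyanskiy, 2024). To our knowledge, the general question has remained open.

To see the difficulty, consider an SBM with five communities on the hypercube $\{0,1\}^D$, with each edge retained with probability of order $1/D$. Uniqueness can fail for this many communities (Gu and Polyanskiy, 2023), so the local argument is unavailable. The hypercube is bipartite, so the error term in the usual interpolation has no sign, even for disassortative communities. Moreover, two vertices share at most two neighbors, so there are no large blocks of interchangeable vertices to which mean-field methods could be applied.

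The goal of this paper is to answer the question affirmatively for all models and all such hosts. We compare two finite systems directly and never compute their common limit. The argument has three layers.

The first layer shows that posterior marginals decouple along a typical host edge, unless revealing a few more labels changes them appreciably. The second layer compares two hosts that map onto a common quotient and are symmetric within its fibers. We maximize the difference of their conditional entropies over all side information, and we show that the maximum is attained when there are no edge observations. The third layer removes the symmetry assumption. It constructs, for every regular host, a vertex-transitive cover that can be compared both with the host and with the complete host.

Section 2 gives the model and the main results, and Sections 3–5 present the three layers. Section 6 discusses related work and Section 7 concludes. All proofs are in Appendices A and B.

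We write $[q]=\{1,\dots,q\}$, and $H$ and $I$ denote entropy and mutual information in nats. For a law $P$ on $[q]$ and a channel $c$ with input set $[q]$, the output law is $Pc$. A permutation of the vertices that preserves a host is called an automorphism.

## 2. Main results on host universality

### 2.1. Model setup

Fix integers $q,k\ge2$, a prior $p$ on $[q]$, a finite alphabet $\mathcal Y$, and a channel $W(y\mid s)$ from $[q]^k$ to $\mathcal Y$.

A *host* on a set $V$ of $n$ vertices is a probability distribution $A$, with rational weights, on tuples $e=(x_1,\dots,x_k)$ of distinct vertices. Let $A_j$ be the law of $x_j$. The *irregularity* and the *codegree* of $A$ are
$$
r(A)=\max_j\|A_j-\mathrm{Unif}(V)\|_{\rm TV},\qquad 
\delta(A)=n\max_{i\ne j}\max_{u,v}A(x_i=u,\ x_j=v).
$$
Always $n\delta(A)\ge1$. We call $A$ *regular* if $r(A)=0$. In that case $\delta(A)$ is the largest conditional probability $A(x_j=v\mid x_i=u)$. Table 1 gives examples.

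**Table 1.** Some regular hosts. Each is uniform on the tuples described.

| Host | Codegree |
|---|---|
| Complete host $K_n$: all tuples of distinct vertices | $1/(n-1)$ |
| Oriented edges of a $D$-regular simple graph | $1/D$ |
| One vertex from each of $k$ equal parts, in any order | $k/((k-1)n)$ |
| Nonconstant $k$-term progressions modulo a prime $n>k$ | $1/(n-1)$ |

The labels $\sigma=(\sigma_v)_{v\in V}$ are i.i.d. with law $p$. Independently of them, draw a Poisson$(\lambda n)$ number of i.i.d. tuples from $A$. Each drawn tuple $e$ produces an independent output with law $W(\cdot\mid\sigma_e)$, where $\sigma_e=(\sigma_{x_1},\dots,\sigma_{x_k})$. The data $G_\lambda$ consist of the tuples and their outputs. Set
$$
f_A(\lambda)=n^{-1}I(\sigma;G_\lambda).
$$

Our quantitative statements use the following condition.

**Condition 1 (Positive channel).** $W(y\mid s)\ge w_0>0$ for all $y$ and $s$.

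Throughout, $C$ denotes a constant that depends only on $q,k,\lambda$ and $w_0$, and may change from line to line.

### 2.2. Universality of the mutual information

**Theorem 1.** *For every $(p,W)$ there is a function $f$ such that $f_A(\lambda)\to f(\lambda)$ for each $\lambda\ge0$, along every sequence of hosts with $\delta(A)+r(A)\to0$. Under Condition 1, every host satisfies*
$$
|f_A(\lambda)-f(\lambda)|\le C\big\{\delta(A)^{1/(15k)}+r(A)\big\}.
$$

No relation between $n$ and $\delta(A)$ is required. The host may be disconnected, bipartite or geometric, and its degree may grow arbitrarily slowly.

In the SBM the absence of an edge is also informative. The next theorem covers this case.

**Theorem 2.** *Let $Q$ be a symmetric nonnegative $q\times q$ matrix. Consider simple graphs with $n$ vertices and average degree $D$, along a sequence with*
$$
D\to\infty,\qquad \sum_v|\deg(v)-D|=o(nD).
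$$
*Given i.i.d. labels with law $p$, form $G$ by retaining each edge $uv$ independently with probability $Q(\sigma_u,\sigma_v)/D$. Then $n^{-1}I(\sigma;G)$ converges to a limit that depends only on $(p,Q)$.*

Complete graphs form one such sequence. Hence every formula for the limiting mutual information of the usual sparse SBM, including that of Coja-Oghlan et al. (2018), holds on all these graphs.

Theorem 1 also gives a universal prediction threshold. Let $I_1$ be the mutual information between an input with law $p^{\otimes k}$ and its output under $W$. Let $Y_e$ be a fresh output at $e$, and define
$$
\mathcal I_A(\lambda)=\mathbb E_{e\sim A}\,I(Y_e;G_\lambda),\qquad 
\lambda_*=\sup\{\lambda\ge0:f(\lambda)=\lambda I_1\}.
$$
Thus $\mathcal I_A$ is the best possible reduction in logarithmic loss when the data are used to predict a new observation.

**Corollary 1.** *Along every sequence of hosts with $\delta(A)+r(A)\to0$, we have $\mathcal I_A(\lambda)\to I_1-f'(\lambda)$ for all but countably many $\lambda>0$. Moreover, $\mathcal I_A(\lambda)\to0$ if $\lambda<\lambda_*$, and $\liminf\mathcal I_A(\lambda)>0$ if $\lambda>\lambda_*$.*

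## 3. Layer 1 analysis: decoupling of posterior marginals

### 3.1. Side information and pinning

Let $\mathcal P$ be the set of probability measures on the simplex of laws on $[q]$ that have mean $p$. It is weakly compact. Given $\alpha\in\mathcal P^V$, generate independent pairs $(R_v,\sigma_v)$ with $R_v\sim\alpha_v$ and $\sigma_v\mid R_v\sim R_v$. The labels are still i.i.d. with law $p$, and $R_v$ is side information about $\sigma_v$. Any further independent observation of $\sigma_v$ can be absorbed into $R_v$ by Bayes' rule, which gives another element of $\mathcal P$.

*Pinning at rate $\theta$* places an independent Poisson$(\theta)$ number of marks at each vertex and reveals the labels of marked vertices. Let $\mathcal D=\mathcal D(t,\alpha,\theta)$ consist of $G_t$, the side information and the pins. Define
$$
F(t,\alpha,\theta)=\frac1nH(\sigma\mid\mathcal D),\qquad 
h(\theta)=\frac1n\sum_vH(\sigma_v\mid\mathcal D),\qquad 
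J=\mathbb E_{e\sim A}H(Y_e\mid\mathcal D).
$$
The function $h$ is nonincreasing and takes values in $[0,\log q]$. Let $P_v$ be the posterior law of $\sigma_v$ given $\mathcal D$, and let $\mu_v$ be the law of the random vector $P_v$.

### 3.2. Decoupling along host edges

For laws $P_1,\dots,P_k$ on $[q]$, let $\eta(P_1,\dots,P_k)$ be the entropy of the output of $W$ when its inputs are independent with these laws. We write $\eta(\mu_1,\dots,\mu_k)$ for its expectation when the $P_j\sim\mu_j$ are independent. Define
$$
J^\otimes=\mathbb E_{e\sim A}\,\eta(\mu_{x_1},\dots,\mu_{x_k}).
$$

**Condition 2 (Small codegree).** The host is regular and $\delta(A)\le\varepsilon^{5k}$, where $0<\varepsilon\le1$.

**Proposition 1.** *Under Conditions 1 and 2, for all $t\in[0,\lambda]$, $\alpha\in\mathcal P^V$ and $\theta\ge0$,*
$$
|J-J^\otimes|\le C\Big\{\varepsilon+\sqrt{h(\theta)-h(\theta+\varepsilon)}\Big\}.
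$$

Two kinds of independence enter here. Given the data, the labels in a typical host edge are nearly independent. Their posterior marginals, viewed as functions of the data, also decouple on average over host edges. The second statement is the harder one, because $J$ involves about as many local averages as there are vertices.

## 4. Layer 2 analysis: comparison of symmetric hosts

Consider hosts $A$ and $B$ on vertex sets $V_A$ and $V_B$. Let $\phi_A:V_A\to X$ and $\phi_B:V_B\to X$ be surjections onto a finite set $X$.

**Condition 3 (Common quotient).** Applying $\phi_A$ and $\phi_B$ coordinatewise sends $A$ and $B$ to the same distribution $\nu$ on $X^k$.

**Condition 4 (Symmetric fibers).** The automorphisms of $A$ that preserve $\phi_A$ act transitively on each fiber of $\phi_A$. The same holds for $B$ and $\phi_B$.

**Proposition 2.** *Assume Conditions 1, 3 and 4, and let both hosts satisfy Condition 2. Then*
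$$
|f_A(\lambda)-f_B(\lambda)|\le C\varepsilon^{1/3}.
$$

The constant does not depend on $|X|$. This matters because we will use both extremes: $X$ a single point, and $X$ the whole vertex set of a host.

## 5. Layer 3 analysis: construction of transitive covers

**Proposition 3.** *For every regular host $A$ on $V$, there are a regular host $\widetilde A$ and a surjection $\phi$ from its vertex set onto $V$ with the following properties.*

1. *$\delta(\widetilde A)\le\delta(A)$, and $\phi$ sends $\widetilde A$ to $A$.*
2. *The automorphisms of $\widetilde A$ act transitively on its vertices.*
3. *The automorphisms that preserve $\phi$ act transitively on each fiber of $\phi$.*

By properties 1 and 3, $\widetilde A$ can be compared with $A$ over $X=V$. By property 2, it can be compared with a complete host over a single point. The cover is very large, but Proposition 2 is insensitive to its size.

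The last proposition removes irregularity. Write $A^{(N)}$ for the host on $V\times[N]$ that draws a tuple from $A$ in a uniformly chosen copy of $V$.

**Proposition 4.** *For every host $A$, there are an integer $N$ and a regular host $A^\circ$ on $V\times[N]$ such that $\delta(A^\circ)\le\delta(A)$ and $\|A^\circ-A^{(N)}\|_{\rm TV}\le k\,r(A)$.*

## 6. Connection with literature

On general hosts, Polyanskiy and Wu (2020) and Abbe and Boix-Adserà (2020) bound information through percolation. These bounds do not identify the mutual information. The results of Giurgiu, Macris and Urbanke (2016) require convexity and a spatially coupled geometry, and the local method of Abbe et al. (2021) and Yu and Polyanskiy (2024) requires uniqueness. Theorem 1 requires neither. For complete hosts it includes the existence of the limit without convexity, but our main concern is the comparison between hosts.

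The analogous question for Gaussian spin glasses was answered recently. The Edwards–Anderson free energy converges to the Sherrington–Kirkpatrick value in large dimension; see arXiv:2612.39737 and its references, and Aronow et al. (2026) for local overlaps. There every host edge carries a weak interaction. Here a vanishing fraction of host edges carry observations of order one, and the order parameter is a distribution of posteriors. We do not use those results.

Several ingredients of our proof come from earlier work.

- Pinning is due to Montanari (2008) and is used systematically by Coja-Oghlan et al. (2018).
- Deducing concentration of posterior statistics from concentration of free energies follows the approach of Barbier and Panchenko (2022). Making it uniform over a family of small entropy is in the spirit of Chatterjee and Dembo (2016).
- The use of a contact point, with one-sided optimality conditions, comes from the Hamilton–Jacobi method of Mourrat (2021). Dominguez and Mourrat (2024) apply that method to the sparse SBM and obtain a one-sided bound in the nonconvex case. We apply it to two finite models, whose roles can be exchanged.
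- The rearrangement step in Lemma 4 is a case of the inequality of Lorentz (1953).
- The cover is a relative of the finite common covers of Leighton (1982).

## 7. Discussions

We have shown that the limiting mutual information of a sparse planted model does not depend on the geometry of an asymptotically regular host with vanishing codegree. The proof gives no formula for the limit, and we have not optimized the exponent in Theorem 1. Corollary 1 concerns prediction along host edges. Recovery of labels across the whole network does depend on geometry, as disconnected hosts show.

Bayes' rule is essential to the argument, since it makes posteriors martingales as information is added. We do not obtain the corresponding equality for unplanted models such as random $k$-SAT.

## Appendix A. Proofs of Theorems 1–2, Corollary 1 and Propositions 1–4

We use two standard facts. Let $\Phi$ be a function of a Poisson process with finite intensity $s\Lambda$, and suppose that adding one point changes $\Phi$ by at most $a$. Then
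$$
\frac{d}{ds}\mathbb E\Phi=\int\mathbb E[\Phi(\cdot+\text{point }z)-\Phi]\,\Lambda(dz), \tag{A.1}
$$
$$
\log\mathbb E e^{u(\Phi-\mathbb E\Phi)}\le s|\Lambda|\,(e^{a|u|}-1-a|u|)\qquad(u\in\mathbb R). \tag{A.2}
$$
See Last and Penrose (2017, Chapter 19) and Wu (2000). Lemmas 1–4 are proved in Appendix B.

**Lemma 1.** *Put $H_W=\sum_sp^{\otimes k}(s)H(W(\cdot\mid s))$. For every host,*
$$
\partial_tF=H_W-J,\qquad \partial_\theta F=-h(\theta).
$$
*Let $U\subset V$ and let $c$ be a channel from $[q]$ to $\mathcal Y$. If each $v\in U$ independently receives, with probability $s$, an additional output of $c$ applied to $\sigma_v$, then*
$$
\partial_sF\big|_{s=0}=-\frac1n\sum_{v\in U}\Big\{\int H(Pc)\,\mu_v(dP)-\sum_ap(a)H(c(\cdot\mid a))\Big\}.
$$
*Under Condition 1, $F$ is jointly continuous in $(t,\alpha,\theta)$.*

### A.1. Proof of Theorem 1

First assume Condition 1 and let $A$ be regular. Put $\varepsilon=\delta(A)^{1/(5k)}$, and take $N\ge k$ with $1/(N-1)\le\delta(A)$. Apply Proposition 2 to $A$ with the identity map and to the cover $(\widetilde A,\phi)$ of Proposition 3. Apply it again to $\widetilde A$ and $K_N$ with constant maps. This gives
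$$
|f_A(\lambda)-f_{K_N}(\lambda)|\le C\delta(A)^{1/(15k)}.
$$
Taking $A$ complete shows that $f_{K_N}(\lambda)$ is a Cauchy sequence. Call its limit $f(\lambda)$. Letting $N\to\infty$ proves the bound for regular hosts.

For two hosts $A,B$ on the same vertex set, couple the data so that they share a Poisson process with intensity $\lambda n\min(A,B)$. Each additional observation carries at most $\log|\mathcal Y|$ information. Hence
$$
|f_A-f_B|\le\lambda\log|\mathcal Y|\cdot\|A-B\|_{\rm TV}.
$$
Also $f_{A^{(N)}}=f_A$, because the copies are independent. Proposition 4 now gives the bound for all hosts.

For a general channel, replace each output by a uniform symbol with probability $\kappa\le1/2$. The new channel satisfies Condition 1. By Fano's inequality, $f_A(\lambda)$ changes by at most $\lambda\{H(\mathrm{Bernoulli}(\kappa))+\kappa\log|\mathcal Y|\}$, uniformly in $A$. Letting $\kappa\to0$ proves convergence to a common limit. ∎

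### A.2. Proof of Theorem 2

Let $A$ be uniform on the oriented edges. Then $\delta(A)=1/D\to0$ and $r(A)\to0$. Fix $M>Q_{\max}:=\max_{a,b}Q(a,b)$. Consider the binary channel $W(1\mid a,b)=Q(a,b)/M$ with $\lambda=M/2$.

For each unoriented edge $e$, let $N_e^1$ and $N_e^0$ count the outputs $1$ and $0$. These counts are sufficient for $\sigma$. Given $\sigma$, they are independent Poisson variables with means $Q(\sigma_e)/D$ and $(M-Q(\sigma_e))/D$. Therefore
$$
I(\sigma;N^1)\le nf_A(M/2)\le I(\sigma;N^1)+I(\sigma;N^0).
$$
Compare the conditional law of $N^0$ with independent Poisson$(M/D)$ variables. Since $\mathrm{KL}(\mathrm{Poi}(a)\,\|\,\mathrm{Poi}(b))\le(a-b)^2/b$ and there are $nD/2$ edges,
$$
I(\sigma;N^0)\le nQ_{\max}^2/(2M).
$$

Given $\sigma$, couple $N_e^1$ with the edge indicator $G_e$, independently over edges, so that $\mathbb E|N_e^1-G_e|\le Q_{\max}^2/D^2$. An integer variable with mean absolute value $O(D^{-2})$ has entropy $O(D^{-2}\log D)$. Hence
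$$
|I(\sigma;N^1)-I(\sigma;G)|\le\sum_eH(N_e^1-G_e)=O(nD^{-1}\log D).
$$
By Theorem 1, all limit points of $n^{-1}I(\sigma;G)$, along all admissible sequences, lie in one interval of length $Q_{\max}^2/(2M)$. Let $M\to\infty$. ∎

### A.3. Proof of Corollary 1

Lemma 1 gives $f_A'=I_1-\mathcal I_A$. Since $\mathcal I_A$ is nonnegative and nondecreasing, $f_A$ is concave and $f_A(\lambda)\le\lambda I_1$. The same holds for $f$. Derivatives of convergent concave functions converge wherever the limit is differentiable, which proves the first assertion.

On $[0,\lambda_*)$ we have $f(\lambda)=\lambda I_1$, so $\mathcal I_A(\lambda)\to0$ there. For $\lambda>\lambda_*$, concavity gives $f_A'(\lambda)\le f_A(\lambda)/\lambda\to f(\lambda)/\lambda<I_1$. ∎

### A.4.  Proof of Proposition 1

Write $\Gamma=h(\theta)-h(\theta+\varepsilon)$. Under Condition 1, the entropy of the output is Lipschitz in the input law, with constant $C$. The proof rests on two lemmas.

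Let $S$ contain each vertex independently with probability $\rho$, independently of everything else. For a position $j\in[k]$, put
$$
w_S(e)=\rho^{1-k}\mathbf 1\{x_i\in S\text{ for all }i\ne j\},\qquad 
M_v(S)=\mathbb E_{e\sim A}[w_S(e)\mid x_j=v].
$$

**Lemma 2.** *Under Condition 2, if $\rho\ge\varepsilon^5/2$, then $\mathbb E_Sw_S(e)=1$ and $\operatorname{Var}M_v(S)\le C\varepsilon^5$.*

A *profile* $m$ assigns to each vertex $v$ a finitely supported measure $m_v$, of mass at most $2$, on channels from $[q]$ to $\mathcal Y$ with all entries at least $w_0$. For the posterior array $P=(P_v)$, set
$$
U(m;P)=\frac1n\sum_v\int H(P_vc)\,m_v(dc).
$$

**Lemma 3.** *Let $\mathcal M$ be a deterministic finite set of profiles, and put $\ell=n^{-1}\log(2|\mathcal M|)$. Under Conditions 1 and 2,*
$$
\mathbb E\max_{m\in\mathcal M}|U(m;P)-\mathbb EU(m;P)|\le C\Big\{\sqrt\Gamma+\frac{\sqrt\ell+\ell}{\varepsilon}\Big\}.
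$$

For arrays $Q^1,\dots,Q^k$ of laws on $[q]$, write
$$
T(Q^1,\dots,Q^k)=\mathbb E_{e\sim A}\,\eta(Q^1_{x_1},\dots,Q^k_{x_k}).
$$

*Step 1: labels decouple given the data.* Take $\rho=1-e^{-\varepsilon}\ge\varepsilon/2$. Put $a_v(S)=I(\sigma_v;\sigma_S\mid\mathcal D)\le\log q$, with $S$ held fixed. Revealing $\sigma_S$ is pinning at rate $\varepsilon$, so $n^{-1}\sum_v\mathbb E_Sa_v(S)=\Gamma$.

If $x_j=v$ and $w_S(e)>0$, then $I(\sigma_v;\sigma_{e\setminus v}\mid\mathcal D)\le a_v(S)$. Multiplying by $w_S(e)$, averaging, and using Lemma 2 gives
$$
\mathbb E_{e\sim A}I(\sigma_{x_j};\sigma_{e\setminus x_j}\mid\mathcal D)
\le\frac1n\sum_v\mathbb E_S[M_v(S)a_v(S)]\le\Gamma+C\varepsilon^{5/2}.
$$
By the chain rule, the mean relative entropy between the posterior of $\sigma_e$ and the product of its marginals is at most $k(\Gamma+C\varepsilon^{5/2})$. Pinsker's inequality yields
$$
|J-\mathbb ET(P,\dots,P)|\le C(\sqrt\Gamma+\varepsilon). \tag{A.3}
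$$

*Step 2: posterior marginals decouple.* Let $P^1,\dots,P^k$ be independent copies of $P$, so that $J^\otimes=\mathbb ET(P^1,\dots,P^k)$. We pass from $T(P^1,\dots,P^1)$ to this expression one position at a time. Fix the position $j$, and denote the arrays in the other positions by $Q^i$, $i\ne j$. They may depend on $P^1$.

Round every $Q^i_u$ to a fixed grid of at most $(C/\varepsilon)^q$ points of the simplex, with $\ell_1$ error at most $\varepsilon$. This changes $T$ by at most $C\varepsilon$.

Now draw $S$ with $\rho=\varepsilon^5$ and insert the weight $w_S(e)$ into the definition of $T$. This leaves its expectation unchanged. Discard the terms with $x_j=v$ and $M_v(S)>2$. Since $z\le2(z-1)^2$ for $z\ge2$, Lemma 2 bounds the expected cost by $C\varepsilon^5$.

For a tuple $e$, let $c_e$ be the channel obtained from $W$ by drawing the inputs $i\ne j$ independently from the rounded laws $Q^i_{x_i}$. Its entries are at least $w_0$, and the corresponding value of $\eta$ is $H(P_{x_j}c_e)$. Thus the remaining sum is $U(m;P^1)$ or $U(m;P^j)$, according to the array in position $j$, with the same random profile $m$.

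This profile depends only on $S$ and on the rounded laws at vertices of $S$. It therefore belongs to a set $\mathcal M_S$, determined by $S$, of size at most $(C/\varepsilon)^{qk|S|}$. Because $1/n\le\delta(A)\le\varepsilon^{10}$, the associated quantity $\ell$ satisfies
$$
\mathbb E_S\ell\le C\varepsilon^5\log(C/\varepsilon)+1/n\le C\varepsilon^4.
$$
Apply Lemma 3, conditionally on $S$, to each of $P^1$ and $P^j$. They have the same law and the bound is uniform over $\mathcal M_S$, so
$$
\mathbb E|U(m;P^1)-U(m;P^j)|\le C(\sqrt\Gamma+\varepsilon).
$$
Summing over $j=2,\dots,k$ and using (A.3) completes the proof. ∎

### A.5. Proof of Proposition 2

We need two order properties of $\eta$.

**Lemma 4.**

*(a) Suppose that $\int H(Pc)\,d\mu_j\ge\int H(Pc)\,d\bar\mu_j$ for every $j$ and every channel $c$ from $[q]$ to $\mathcal Y$. Then $\eta(\mu_1,\dots,\mu_k)\ge\eta(\bar\mu_1,\dots,\bar\mu_k)$.*

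*(b) For each $j$, let $\mu_j(u)$, $0\le u\le\gamma$, be the law of the posterior of a label given data that increase with $u$. Put $\bar\mu_j=\gamma^{-1}\int_0^\gamma\mu_j(u)\,du$. Then*
$$
\frac1\gamma\int_0^\gamma\eta(\mu_1(u),\dots,\mu_k(u))\,du\le\eta(\bar\mu_1,\dots,\bar\mu_k).
$$

For $\alpha\in\mathcal P^X$, give every vertex in the fiber over $x$ the side information law $\alpha_x$, in both hosts. By Condition 4, the law of a posterior marginal is constant on each fiber. By regularity and Condition 3, the fiber over $x$ contains the same proportion $\kappa_x>0$ of the vertices in both hosts.

Put $\gamma=\varepsilon^{1/3}$ and $b=1+\log q$. For a number $\omega>0$ to be chosen below, define
$$
\Psi(t,\alpha,\theta)=F_A(t,\alpha,\theta)-\frac1\gamma\int_0^\gamma F_B(t,\alpha,u)\,du-\omega t+b\theta-\frac{\theta^2}{2\gamma}.
$$
This function is continuous and tends to $-\infty$ as $\theta\to\infty$, uniformly in $(t,\alpha)$. It therefore attains its maximum on $[0,\lambda]\times\mathcal P^X\times[0,\infty)$. Fix a maximizer $(t,\alpha,\theta)$.

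At this point let $\mu_x$ be the law of a posterior marginal over $x$ in host $A$. Let $\mu_x^B(u)$ be the corresponding law in host $B$ with pinning rate $u$. Denote by $\bar\mu_x$ and $\bar J_B$ the averages of $\mu_x^B(u)$ and $J_B(u)$ over $u\in[0,\gamma]$.

*Step 1: optimality in $\theta$.* The derivative $\partial_\theta\Psi=-h_A(\theta)+b-\theta/\gamma$ is positive at zero. Hence the maximizer is interior and $h_A(\theta)=b-\theta/\gamma$. Comparing $\theta$ with $\theta+2\varepsilon$ gives
$$
\int_0^{2\varepsilon}\{h_A(\theta)-h_A(\theta+u)\}\,du\le\frac{2\varepsilon^2}\gamma .
$$
Since $h_A$ is nonincreasing, $h_A(\theta)-h_A(\theta+\varepsilon)\le2\varepsilon/\gamma=2\gamma^2$. Proposition 1 implies
$$
J_A\ge\mathbb E_\nu\,\eta(\mu_{x_1},\dots,\mu_{x_k})-C\gamma. \tag{A.4}
$$

*Step 2: optimality in $\alpha$.* Fix $x\in X$ and a channel $c$. Give each vertex over $x$, in both hosts, an additional output of $c$ with probability $s$. This replaces $\alpha_x$ by another element of $\mathcal P$, so $\partial_s\Psi\le0$ at $s=0$. By Lemma 1,
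$$
-\kappa_x\int H(Pc)\,d\mu_x+\kappa_x\int H(Pc)\,d\bar\mu_x\le0.
$$
This holds for all $x$ and $c$. Lemma 4(a) gives
$$
\mathbb E_\nu\,\eta(\mu_{x_1},\dots,\mu_{x_k})\ge\mathbb E_\nu\,\eta(\bar\mu_{x_1},\dots,\bar\mu_{x_k}). \tag{A.5}
$$

*Step 3: averaging in host $B$.* We have
$$
\frac1\gamma\int_0^\gamma\{h_B(u)-h_B(u+\varepsilon)\}\,du\le\frac{\varepsilon\log q}\gamma=\gamma^2\log q.
$$
Proposition 1, Jensen's inequality and Lemma 4(b) show that
$$
\bar J_B\le\mathbb E_\nu\,\eta(\bar\mu_{x_1},\dots,\bar\mu_{x_k})+C\gamma. \tag{A.6}
$$

*Step 4: the maximum occurs at $t=0$.* Combining (A.4)–(A.6) gives $\bar J_B-J_A\le C_0\gamma$, where $C_0>0$ does not depend on $\omega$. Choose $\omega=2C_0\gamma$. At the maximizer,
$$
\partial_t\Psi=\bar J_B-J_A-\omega<0,
$$
which forces $t=0$.

Without edge observations, both conditional entropies equal $e^{-\theta}\sum_x\kappa_x\int H(P)\,\alpha_x(dP)$ at pinning rate $\theta$. Consequently,
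$$
\max\Psi\le\gamma\log q+b^2\gamma/2.
$$
Finally, evaluate $\Psi$ at $t=\lambda$, with no side information and $\theta=0$. Since $F_B$ decreases with the pinning rate, this value is at least $f_B(\lambda)-f_A(\lambda)-\omega\lambda$. Thus $f_B(\lambda)-f_A(\lambda)\le C\gamma$. Exchanging $A$ and $B$ proves the proposition. ∎

### A.6. Proof of Proposition 3

Since $A$ has rational weights, it is the law of $(\pi_1(\omega),\dots,\pi_k(\omega))$ for $\omega$ uniform on a finite set $\Omega$ and suitable maps $\pi_j:\Omega\to V$. Call a map $\Omega\to V$ *balanced* if all its fibers have size $|\Omega|/n$. Regularity says that each $\pi_j$ is balanced.

Let $\widetilde V$ be the set of balanced maps. Let $\widetilde A$ be the law of
$$
(\pi_1\circ\tau,\dots,\pi_k\circ\tau),
$$
where $\tau$ is a uniform permutation of $\Omega$. Its entries are distinct because the $\pi_j$ are distinct. Fix $\omega_0\in\Omega$ and put $\phi(g)=g(\omega_0)$. Since $\tau(\omega_0)$ is uniform, $\phi$ sends $\widetilde A$ to $A$.

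Every permutation $\tau_0$ of $\Omega$ induces the automorphism $g\mapsto g\circ\tau_0$. Any two balanced maps are related by such a permutation. This proves property 2 and the regularity of $\widetilde A$. If the two maps agree at $\omega_0$, then $\tau_0$ can be chosen to fix $\omega_0$, and the automorphism preserves $\phi$. This proves property 3.

Finally, given $\pi_i\circ\tau=g$, the point $\tau(\omega_0)$ is uniform on $\pi_i^{-1}(g(\omega_0))$. For $j\ne i$, it follows that
$$
\mathbb P(\pi_j\circ\tau=g'\mid\pi_i\circ\tau=g)
\le A\big(x_j=g'(\omega_0)\mid x_i=g(\omega_0)\big)\le\delta(A).\qquad∎
$$

### A.7. Proof of Proposition 4

On the support of $A$, define
$$
A^-(e)=A(e)\min\Big\{1,\ \min_j\frac1{nA_j(x_j)}\Big\}.
$$
All marginals of $A^-$ are at most $1/n$. Its missing mass $\beta$ satisfies
$$
\beta\le\sum_j\sum_v(A_j(v)-1/n)_+\le k\,r(A).
$$
If $\beta=0$, take $A^\circ=A$. Otherwise put $d_j(v)=1/n-A^-_j(v)$. Each $d_j$ is nonnegative and has total mass $\beta$.

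Choose $N\ge k$ with $1/(N-1)\le\delta(A)$. Let $A^\circ$ be the sum of two measures. The first is $A^-$, placed in a uniformly chosen copy of $V$. The second is $\beta^{1-k}\prod_jd_j(x_j)$, with its $k$ entries placed in $k$ distinct uniformly chosen copies.

Every marginal of $A^\circ$ equals $1/(nN)$. A pair of vertices in one copy has mass at most $\delta(A)/(nN)$. A pair in different copies has mass at most $1/(nN(N-1))$. Hence $\delta(A^\circ)\le\delta(A)$. Both $A^\circ$ and $A^{(N)}$ dominate the first measure, so their total variation distance is at most $\beta$. ∎

## Appendix B. Proofs of the key lemmas

### B.1. Proof of Lemma 1

An additional observation at $e$ reduces $H(\sigma\mid\mathcal D)$ by $I(\sigma;Y_e\mid\mathcal D)=H(Y_e\mid\mathcal D)-H_W$. Here we use that the entries of $e$ are distinct. An additional mark at $v$ reduces it by $H(\sigma_v\mid\mathcal D)$. The first two identities follow from (A.1).

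The conditional entropy is a polynomial in $s$. Its derivative at zero is minus the sum of the information gains from single additional outputs, which gives the third identity.

Finally, $F$ is the integral against $\bigotimes_v\alpha_v$ of the normalized conditional entropy under the product prior $\bigotimes_vR_v$. This integrand is bounded and jointly continuous in $(t,R,\theta)$, which proves continuity. ∎

### B.2. Proof of Lemma 2

The entries of $e$ are distinct, so $\mathbb E_Sw_S(e)=1$. Draw $e$ and $e'$ independently from $A(\cdot\mid x_j=v)$. They share a vertex other than $v$ with probability at most $k^2\delta(A)$. If they do not, then $\mathbb E_S[w_S(e)w_S(e')]=1$. In all cases this expectation is at most $\rho^{1-k}$. Thus
$$
\operatorname{Var}M_v(S)\le k^2\delta(A)\rho^{1-k}\le C\varepsilon^5.\qquad∎
$$

### B.3. Proof of Lemma 3

We approximate $U(m;P)$ by a conditional entropy that has exponential concentration.

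For $s\in[0,1]$, draw an independent Poisson process of *probes* $(v,c)$ with intensity $s\varepsilon\,m_v(dc)/2$. Each probe returns an independent output of $c$ applied to $\sigma_v$. Let $K_s(m)$ be the entropy of these outputs given the probes and the realized value of $\mathcal D$, averaged over the probes. It is a function of $\mathcal D$. Let $P_v^s$ be the posterior of $\sigma_v$ given $\mathcal D$, the probes and their outputs. By (A.1) and the chain rule,
$$
\frac{2K_1(m)}{\varepsilon n}=\int_0^1\frac1n\sum_v\int\mathbb E[H(P_v^sc)\mid\mathcal D]\,m_v(dc)\,ds. \tag{B.1}
$$

Each vertex is probed at rate at most $\varepsilon$. The probe data can therefore be generated from additional pins at rate $\varepsilon$ and independent randomness. Let $P_v^+$ be the posterior given $\mathcal D$ and these pins. Then $P_v^s$ is a conditional expectation of $P_v^+$, and Jensen's inequality gives
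$$
\mathbb E[\|P_v^s-P_v\|_1\mid\mathcal D]\le\mathbb E[\|P_v^+-P_v\|_1\mid\mathcal D].
$$
Together with (B.1), this shows that, simultaneously for all profiles,
$$
\Big|U(m;P)-\frac{2K_1(m)}{\varepsilon n}\Big|\le C\xi,\qquad 
\xi=\frac1n\sum_v\mathbb E[\|P_v^+-P_v\|_1\mid\mathcal D]. \tag{B.2}
$$
Pinsker's inequality gives $\mathbb E\xi\le\sqrt{2\Gamma}$.

It remains to prove concentration of $K_1(m)$. Absorb the original pins into the $R_v$, and define
$$
Z=\sum_{\tau\in[q]^V}\prod_vR_v(\tau_v)\prod_{(e,y)\in G_t}W(y\mid\tau_e).
$$
Define $Z^m$ by including also a factor $c(y\mid\tau_v)$ for each probe $(v,c)$ with output $y$, at $s=1$. The conditional probability of the probe outputs is $Z^m/Z$. Hence
$$
K_1(m)=\mathbb E[L\mid\mathcal D],\qquad L=\log Z-\log Z^m.
$$

Generate each output from its input labels and an independent uniform variable attached to its Poisson point. Then $L$ is a function of the independent pairs $(R_v,\sigma_v)$ and of an independent Poisson process with total intensity at most $(\lambda+1)n$. Adding one point changes $L$ by at most $2\log(1/w_0)$. Thus (A.2) applies conditionally on the pairs.

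If all points involving $v$ are deleted, $L$ no longer depends on $(R_v,\sigma_v)$. By regularity, the expected number of these points is at most $k\lambda+1$. Consequently, changing one pair changes the expectation of $L$ over the Poisson process by at most $C$. Combining (A.2) with McDiarmid's bounded differences inequality gives
$$
\log\mathbb E e^{u(L-\mathbb EL)}\le Cnu^2\qquad(|u|\le1).
$$
By Jensen's inequality, the same bound holds for $K_1(m)$. For $0<u\le1$, the exponential maximal inequality now gives
$$
\mathbb E\max_{m\in\mathcal M}|K_1(m)-\mathbb EK_1(m)|\le\frac{n\ell}{u}+Cnu.
$$
Take $u=\min(1,\sqrt\ell)$ and use (B.2). ∎

### B.4. Proof of Lemma 4

For (a), fix all arguments of $\eta$ except the $j$th. The resulting function is $P\mapsto H(Pc)$ for a channel $c$. Replace the measures one at a time and integrate over the other arguments.

For (b), take $k$ independent experiments. The $j$th has a label $s_j$ and increasing data $D_j(u)$ with posterior law $\mu_j(u)$. Let $Y$ be an output of $W$ on $(s_1,\dots,s_k)$, and put
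$$
g(u_1,\dots,u_k)=H(Y\mid D_1(u_1),\dots,D_k(u_k))=\eta(\mu_1(u_1),\dots,\mu_k(u_k)).
$$
Write $D_{-j}$ for the data of the other experiments. Raising the $j$th argument from $u$ to $u'>u$ decreases $g$ by
$$
I(Y;D_j(u')\mid D_j(u),D_{-j})=I(Y,D_{-j};D_j(u')\mid D_j(u)),
$$
where the equality uses independence of the experiments. The right side is nondecreasing in the other arguments. Therefore, for any fixed first $j-1$ arguments $z$ and any $u,u'$,
$$
g(z,u,u,\dots,u)+g(z,u',u',\dots,u')\le g(z,u',u,\dots,u)+g(z,u,u',\dots,u').
$$
Average over independent uniform $u,u'\in[0,\gamma]$. This shows that making the $j$th argument independent of the later ones cannot decrease the mean of $g$. Repeating for $j=1,\dots,k-1$ proves (b). ∎
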